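\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathfrak b}
\DeclareMathOperator{\sing}{sing}

\begin{document}

\title[Adiabatic limits and singularities of minimizing maps]{Adiabatic limits and the singularities of energy minimizing maps into round spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58E20, 35B25, 35J47}
\keywords{adiabatic limit, minimizing harmonic map, singular set, isolated singularity.}

\begin{abstract}
The singular set of an energy minimizing map is known to be rectifiable. We show that it can nevertheless be a Cantor set. Every closed subset of $\R^{n-8}$ is the singular set of a minimizing map from an $n$-dimensional domain into the round $S^7$, for a smooth domain metric arbitrarily close to the Euclidean one. For the Euclidean metric itself, we show that an isolated singularity of a minimizing map into a round sphere can have any degree and can represent any stable homotopy class.
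\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and background}

A map $u\in W^{1,2}_{loc}(\Omega,N)$ between Riemannian manifolds is \emph{minimizing} if no compactly supported modification lowers its Dirichlet energy. In 1982 Schoen and Uhlenbeck \cite{SU} proved that such a map is smooth outside a closed set $\sing u$ of codimension at least three. This paper asks which singularities actually occur. We answer two forms of the question for round spheres as targets.

\medskip
\noindent{\bf Singular sets.} The set $\sing u$ is rectifiable, by the work of Simon \cite{S95} for analytic targets and of Naber and Valtorta \cite{NV} in general. For maps from $B^4$ to $S^2$ it consists of points and H\"older curves \cite{HL}. For maps into $S^q$ with $q\geq7$ it has codimension at least seven \cite{Li}. The general theorems do not exclude Cantor sets, sets of fractional dimension, or infinitely many components near one point. Whether these occur is an old problem of the regularity theory; see \cite{H} for background.

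Weakly harmonic maps that do not minimize can be discontinuous everywhere \cite{R}. For minimal submanifolds the corresponding problem was solved, with smooth ambient metrics, by Simon \cite{S23} for stable hypersurfaces and by Liu \cite{Liu} for area minimizers of higher codimension. We know of no such example for minimizing maps. Our first theorem provides all closed sets of a linear subspace.

\begin{theorem}\label{thm:set}
Let $n\geq9$, let $K\subset\R^{n-8}$ be closed and let $\Omega=B^8\times\R^{n-8}$. There are a smooth metric $g$ on $\Omega$ and a minimizing map $u:(\Omega,g)\to S^7$ into the round sphere such that
$$\sing u=\{0\}\times K.$$
For any given $j$, the metric can be chosen arbitrarily close to the Euclidean metric in $C^j(\Omega)$.
\end{theorem}

In particular, every number in $[0,n-8]$ is the Hausdorff dimension of the singular set of a minimizing map. The metric $g$ is not analytic, and we do not decide whether fractional dimensions occur for analytic metrics.

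\medskip
\noindent{\bf Isolated singularities.} An isolated singularity has a homotopy class, given by restricting $u$ to a small sphere. For minimizing maps from $B^3$ to $S^2$, Brezis, Coron and Lieb \cite{BCL} showed that the degree is always $\pm1$. If one tangent map is smooth off the origin and the target is analytic, then the tangent map is unique and determines the class \cite{S83}. In high dimensions no such rigidity holds in general, even for the Euclidean metric.

\begin{theorem}\label{thm:point}
Let $a\geq1$ and $k\geq0$. Let $P_0:\R^a\to\R^{k+1}$ be a polynomial map with no zero in a punctured neighbourhood of the origin. There is a minimizing map $u$ from the Euclidean unit ball of $\R^7\times\R^a$ to the round sphere $S^{k+7}\subset\R^{k+1}\times\R^7$ with the following properties.
\begin{enumerate}
\item $\sing u=\{0\}$.
\item The unique tangent map at $0$ is $(x,y)\mapsto(0,x/|x|)$.
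\item On small spheres about $0$, $u$ is homotopic to the sevenfold suspension of $P_0/|P_0|$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For $n\geq9$, every integer is the degree of an isolated singularity of a minimizing map $B^n\to S^{n-1}$. Every element of the stable homotopy groups of spheres is the class of an isolated singularity of a minimizing map from a Euclidean ball to a round sphere.
\end{corollary}

\noindent{\bf The adiabatic limit.} We use the scheme by which Janner \cite{J}, following Dostoglou and Salamon \cite{DS}, constructs Yang-Mills flow lines on a product with a small fibre. There, a map from the base to the moduli space of solutions on the fibre gives a first approximation. Estimates in $\eps$-dependent norms and a Newton iteration then give an exact solution.

Here the fibre is $\R^7$. The solutions on the fibre are the smooth harmonic maps of J\"ager and Kaul \cite{JK} that are asymptotic to $(0,x/|x|)$, and their moduli space is $\R^{k+1}\setminus\{0\}$. The parameter $\eps$ is the size of the fibre solution and varies along the base. Singularities appear where it vanishes.

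Several further ideas come from elsewhere. Deducing minimality from Hardy's inequality goes back to \cite{JK}. Theorem \ref{thm:point} is closest to Sz\'ekelyhidi's construction \cite{Sz} of minimal hypersurfaces with cylindrical tangent cones, in which smoothings of a cone are glued along a Jacobi field. Inverting the linearization at high order of vanishing is due to Caffarelli, Hardt and Simon \cite{CHS}. Opening a singularity by an amount that is flat along $K$, and correcting the metric afterwards, is Simon's idea \cite{S23}.

For a round target this last idea cannot be applied to the cone itself. The cone maps into an equator, and a change of the domain metric produces no force transverse to it. We apply it to a map given by Theorem \ref{thm:point}.

\medskip
\noindent{\bf Outline.} Sections \ref{s:eq} and \ref{s:fibre} treat equivariant maps and the solutions on the fibre. We construct the first approximation in Section \ref{s:app}, prove the linear estimates in Section \ref{s:lin} and carry out the iteration in Section \ref{s:newton}. In Section \ref{s:bar} we perturb a linear space of singularities away from $K$. Section \ref{s:apriori} shows that the perturbed map is smooth, and Section \ref{s:metric} corrects the metric. The main theorems are deduced in Section \ref{s:main}.

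\section{Equivariant maps}\label{s:eq}

We work on open subsets of $\R^7\times\R^d$ and write $r=|x|$ and $\omega=x/r$ for $x\in\R^7$. The \emph{axis} is $\{r=0\}$. Hardy's inequality reads
\begin{equation}\label{hardy}
\frac{25}{4}\int\frac{|\xi|^2}{r^2}\leq\int|\nabla\xi|^2,\qquad \xi\in W^{1,2}_0 .
\end{equation}

\begin{lemma}\label{l:min}
Let $u$ be a sphere-valued map that is smooth and harmonic for a metric $g$ off the axis, with $|\nabla u|^2\leq 6.24\,r^{-2}$. If $g$ is close enough to the Euclidean metric in $C^0$, then $u$ is minimizing for $g$.
\end{lemma}

\begin{proof}
The map lies in $W^{1,2}_{loc}$. It is weakly harmonic because the axis has capacity zero. If $v$ is a competitor, then $2\langle u,v-u\rangle=-|v-u|^2$. Testing the equation with $v-u$ gives
$$\int\big(|\nabla v|_g^2-|\nabla u|_g^2\big)\,dv_g=\int\big(|\nabla(v-u)|_g^2-|\nabla u|_g^2\,|v-u|^2\big)\,dv_g,$$
which is nonnegative by \eqref{hardy}.
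\end{proof}

A map or vector field with values in $\R^{k+1}\times\R^7$ is \emph{equivariant} if it has the form $(\varphi,\rho\,\omega)$ with $\varphi$ and $\rho$ invariant under $O(7)$. For $k=0$, the map $(\cos h,\sin h\;\omega)$ is harmonic off the axis exactly when
\begin{equation}\label{scalar}
\Delta h=3r^{-2}\sin 2h .
\end{equation}
An invariant function can also be read as a function on $\R^3\times\R^d$, with $r$ the radius in $\R^3$. Let $\Delta'$ be the Laplacian of that space. Then $\Delta=\Delta'+4r^{-1}\partial_r$ and
\begin{equation}\label{conj}
\big(\Delta+6r^{-2}\big)\big(r^{-2}W\big)=r^{-2}\Delta'W .
\end{equation}

\begin{lemma}\label{l:comp}
On a bounded open set, the Dirichlet problem for \eqref{scalar} has a unique solution in $W^{1,2}$, and the weak comparison principle holds. If $h,h'$ are bounded invariant solutions, then $r^2|h-h'|$ is subharmonic for $\Delta'$.
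\end{lemma}

\begin{proof}
The right side of \eqref{scalar} has Lipschitz constant $6r^{-2}$ in $h$, and $6<25/4$. By \eqref{hardy} the associated functional is coercive and strictly convex. Comparison follows by testing with the positive part of a difference.

Kato's inequality gives $(\Delta+6r^{-2})|h-h'|\geq0$ off the axis. Now use \eqref{conj}, and note that the axis of $\R^3\times\R^d$ is removable for bounded subharmonic functions.
\end{proof}

We also use the following theorem of \cite{HKW,GH}.

\smallskip
\noindent{\bf (R)} \emph{A weakly harmonic map from a Euclidean ball of radius $\lambda$ into a geodesic ball of radius $\pi/4$ in a round sphere is smooth. On the concentric ball of half the radius, $|\nabla^ju|\leq C_j\lambda^{-j}$.}

\section{The solutions on the fibre}\label{s:fibre}

The next lemma is essentially contained in \cite{JK}.

\begin{lemma}\label{l:model}
There is a solution $H:(0,\infty)\to(0,\pi/2)$ of $H''+6s^{-1}H'=3s^{-2}\sin2H$ with the following properties.
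\begin{enumerate}
\item $H(s)/s$ is a positive smooth function of $s^2$ up to $s=0$.
\item $T:=\cot H=s^{-2}+O(s^{-3})$ as $s\to\infty$, and this expansion can be differentiated.
\item For some $\theta\in(0,1)$, the function $V_*:=H'^2+6s^{-2}\sin^2H$ satisfies
$$V_*\leq 6s^{-2},\qquad V_*\leq 6.1\,(s^2+\theta^2)^{-1}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $\log s$ the equation is $\ddot H+5\dot H=3\sin2H$. The origin is a saddle with exponents $1$ and $-6$. Its unstable trajectory is an odd power series in $s$, which gives (1).

This trajectory starts in the region $0<H<\pi/2$, $0<\dot H<\sin2H$. It cannot leave the region, since $\ddot H>0$ on the lower boundary and
$$(\dot H-\sin2H)\dot{\ }=-2\sin2H\,(1+\cos2H)<0$$
on the upper one. Hence it converges to the node $H=\pi/2$, whose exponents are $-2$ and $-3$. As $(\log\tan H)\dot{\ }\leq2$, the coefficient of $s^{-2}$ is positive. We rescale $s$ to make it $1$, which gives (2).

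Finally $s^2V_*\leq\sin^22H+6\sin^2H\leq6$. Since $V_*$ is also bounded, (3) holds for small $\theta$.
\end{proof}

For $\nu\in\R^{k+1}$ with $|\nu|\leq1$ and $e>0$ put
$$\mathcal U(x;\nu,e):=\frac{\big(\nu\,T(r/e),\,\omega\big)}{\sqrt{1+|\nu|^2T(r/e)^2}} .$$
For $\nu\neq0$ this is smooth across $x=0$. For $|\nu|=1$ it is a harmonic map on $\R^7$ with energy density $e^{-2}V_*(r/e)$, and its first component is asymptotic to $e^2\nu/r^2$. So $e^2\nu$ is a coordinate on the moduli space $\R^{k+1}\setminus\{0\}$.

\section{A first approximation}\label{s:app}

Let $P_0$ be as in Theorem \ref{thm:point}. By the {\L}ojasiewicz inequality there is an integer $q\geq1$ with $|P_0(y)|\geq c|y|^q$ near $0$. Set
$$\kappa:=2q+3,\qquad m:=12\kappa,\qquad M:=16\kappa,\qquad P:=|y|^mP_0 .$$
We write $\sigma=(r^2+|y|^2)^{1/2}$ and work on $0<\sigma<2R$ with $R$ small. Constants do not depend on $R$, and $o(1)$ refers to $R\to0$.

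The polynomial
$$\Psi:=\sum_{j\geq0}\frac{(-1)^jr^{2j}}{(2j+1)!}\,\Delta_y^jP$$
satisfies $\Delta'\Psi=0$, $\Psi=O(\sigma^m)$ and $\Psi-P=O(r^2\sigma^{m-2})$. Define
$$\eps:=\big(|\Psi|^2+r^2\sigma^{2m}\big)^{1/4},\qquad \nu:=\Psi/\eps^2,\qquad \ell:=(r^2+\theta^2\eps^2)^{1/2}.$$
Treating the cases $r\leq\sigma^{q+1}$ and $r\geq\sigma^{q+1}$ separately, we find
\begin{equation}\label{epsbound}
c\,\sigma^{m+q+1}\leq\eps^2\leq C\sigma^m .
\end{equation}
In particular $\eps\leq C\sigma^{6\kappa}$ and $\ell\leq C\sigma$. The function $\eps^4$ is a polynomial in $r^2$ and $y$ that vanishes to order $2m$. Therefore $\pi:=(\nu,\log\eps)$ satisfies
\begin{equation}\label{slow}
|\nabla\pi|\leq C\sigma^{-\kappa},\quad|\nabla^2\pi|\leq C\sigma^{-2\kappa},\quad|\nabla_x\pi|\leq Cr\sigma^{-2\kappa},\quad 1-|\nu|^2\leq Cr^2\sigma^{-2\kappa}.
\end{equation}
It follows that $|\nabla\ell|\leq C$ and that, for fixed $\beta>0$,
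\begin{equation}\label{laplell}
-\Delta\ell^{-\beta}=\beta\big((5-\beta)r^2+7\theta^2\eps^2\big)\ell^{-\beta-4}+O\big(\sigma^{-2\kappa}\eps^2\ell^{-\beta-2}\big).
\end{equation}

The first approximation is
$$u_1=(\varphi_1,\rho_1\omega):=\mathcal U(x;\nu,\eps).$$
It is smooth for $\sigma>0$, because $|\nu|=1$ on the axis. Let $V:=|\nabla u_1|^2$ and $\tau:=\Delta u_1+Vu_1$.

\begin{lemma}\label{l:app}
For $R$ small and $j=0,1,2$ the following estimates hold.
\begin{enumerate}
\item $|\nabla^ju_1|\leq C\ell^{-j}$ and $|\nabla^j\varphi_1|\leq C\eps\ell^{-j-1}$.
\item $V\leq(6.1+o(1))\ell^{-2}$ and $|V-6\ell^{-2}|\leq C\eps^2\ell^{-4}$.
\item $|\tau|\leq C\sigma^{-2\kappa}(\eps/\ell)^3$.
\item For $r\geq\eps$ we have $\varphi_1=r^{-2}\Psi+\mathcal R$, with $|\mathcal R|\leq C(\eps/r)^3$ and $r|\nabla\mathcal R|\leq C\sigma^{-\kappa}(\eps/r)^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s=r/\eps$. We call a quantity \emph{frozen} if it is computed from $\mathcal U(\cdot\,;\nu,\eps)$ with $\nu$ and $\eps$ held constant.

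Suppose first that $s\leq1$. Then $|\nu|=1+o(1)$, and $\mathcal U$ is a smooth function of $x/\eps$ and $\nu$ on a compact set. By \eqref{slow}, the terms in $V$ and $\tau$ that contain derivatives of $\pi$ are $O(\sigma^{-2\kappa})$. For the mixed terms this uses the bound on $\nabla_x\pi$. The frozen values differ from their values at $|\nu|=1$ by
$$O\big((1-|\nu|^2)\eps^{-2}\big)=O(\sigma^{-2\kappa}).$$

Now let $s\geq1$. By Lemma \ref{l:model}, $\varphi_1=\nu s^{-2}+\mathcal R$, where $\mathcal R$ and its derivatives with respect to $\log s$ and $\nu$ are $O(s^{-3})$. Since $\nu s^{-2}=r^{-2}\Psi$, this gives (4).

By \eqref{conj}, $\Delta(r^{-2}\Psi)=-6r^{-4}\Psi$, and this equals the frozen value. By \eqref{slow}, $\Delta\mathcal R$ differs from its frozen value by $O(\sigma^{-2\kappa}s^{-3})$, and $V$ differs from its frozen value by $O(\sigma^{-2\kappa}s^{-4})$.

The parameter $|\nu|^2$ enters the frozen quantities only through terms containing $|\nu|^2T^2$, $|\nu|^2TT'$ or $|\nu|^2T'^2$ and their derivatives. Hence the frozen density differs from $\eps^{-2}V_*(s)$ by $O((1-|\nu|^2)\eps^{-2}s^{-6})$. The first component of the frozen tension vanishes for $|\nu|=1$, so it is $O((1-|\nu|^2)\eps^{-2}s^{-8})$. By \eqref{slow} these two errors are $O(\sigma^{-2\kappa}s^{-4})$ and $O(\sigma^{-2\kappa}s^{-6})$. The second component of $\tau$ is controlled by the first, because $\tau\perp u_1$ and $\rho_1\geq c$.

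In both cases we obtain (3) and
$$|V-\eps^{-2}V_*(s)|\leq C\sigma^{-2\kappa}(\eps/\ell)^4 .$$
Since $\eps\sigma^{-2\kappa}=o(1)$ and $V_*=6s^{-2}+O(s^{-6})$, this implies (2). Statement (1) follows from the chain rule, \eqref{slow} and $\eps\sigma^{-2\kappa}=o(1)$.
\end{proof}

\section{Norms and linear estimates}\label{s:lin}

Let $\Pi$ be the orthogonal projection onto $u_1^\perp$. On equivariant fields $\psi\perp u_1$ we consider the Jacobi operator
$$\mathcal D\psi:=-\Pi\Delta\psi-V\psi .$$
The normal part of $\Delta\psi$ is of first order:
\begin{equation}\label{normal}
\langle\Delta\psi,u_1\rangle=-2\langle\nabla\psi,\nabla u_1\rangle-\langle\psi,\Delta u_1\rangle .
\end{equation}
With the weight $\bb:=\sigma^M\ell^{-5/2}$ we define
$$\|\psi\|_1:=\sup_{0<\sigma<R}\frac{|\psi|+\ell|\nabla\psi|}{\bb},\qquad \|F\|_0:=\sup_{0<\sigma<R}\frac{\ell^2|F|}{\bb}.$$
By \eqref{epsbound}, Lemma \ref{l:app} and the choice of $m$ and $M$,
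\begin{equation}\label{small}
\bb\leq C\sigma,\qquad\|\tau\|_0\leq CR^{3/2}.
\end{equation}

\begin{theorem}\label{t:lin}
For $R$ small there is a linear operator $\mathcal G$ on equivariant fields orthogonal to $u_1$ such that $\mathcal D\mathcal GF=F$ on $0<\sigma<R$ and $\|\mathcal GF\|_1\leq C\|F\|_0$.
\end{theorem}

\begin{proof}
We construct an operator with these properties up to an error of norm $o(1)$. A Neumann series then gives $\mathcal G$. Let $\|F\|_0\leq1$, and extend $F$ by zero.

\smallskip
\noindent{\bf Step 1.} \emph{The region near the axis.} Let $\mathcal W=\{r<\lambda\sigma,\ \sigma<2R\}$. By \eqref{laplell},
$$-\Delta\ell^{-5/2}\geq\big(\tfrac{25}4-o(1)\big)\ell^{-9/2}.$$
The terms of $\Delta\bb$ in which $\sigma^M$ is differentiated are bounded by $C(\ell/\sigma)\bb\ell^{-2}$. By Lemma \ref{l:app}(2) we can therefore fix $\lambda>0$ such that, for small $R$,
\begin{equation}\label{barrier}
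-\Delta\bb-V\bb\geq\tfrac1{10}\bb\ell^{-2}\qquad\text{on }\mathcal W .
\end{equation}

The form $\int|\nabla\psi|^2-V|\psi|^2$ is coercive on $W^{1,2}_0(\mathcal W)$ by \eqref{hardy}. Also $rF\in L^2$ and $\bb\in W^{1,2}$, since $\bb$ is bounded. So $\mathcal D\psi_1=F$ has a unique solution $\psi_1\perp u_1$ in $W^{1,2}_0(\mathcal W)$, and it is equivariant.

Kato's inequality gives $-\Delta|\psi_1|-V|\psi_1|\leq|F|$. We subtract ten times \eqref{barrier} and test with $(|\psi_1|-10\bb)_+$, which yields $|\psi_1|\leq10\bb$. By \eqref{normal} and interior estimates on balls of radius $c\ell$, we have $\ell|\nabla\psi_1|\leq C\bb$ for $r\leq\frac34\lambda\sigma$ and $\sigma<R$.

Let $\vartheta$ be a smooth function of $r/\sigma$ that equals $1$ on $[0,\frac12\lambda]$ and $0$ beyond $\frac34\lambda$. On $\sigma<R$, the field $F_2:=F-\mathcal D(\vartheta\psi_1)$ is supported in $r\geq\frac12\lambda\sigma$ and is $O(\sigma^{M-9/2})$. Let $F'$ be its $\R^{k+1}$-component, extended by zero.

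\smallskip
\noindent{\bf Step 2.} \emph{The remaining region.} We solve $-\Delta'\Theta=r^2F'$ on $\R^3\times\R^a$. To do so, integrate $r^2F'$ against the Newtonian kernel minus its Taylor polynomial of degree $M-1$ at the origin. The right side is $O(\sigma^{M-5/2})$ and $M-\frac12$ is not an integer. Hence the invariant solution obtained in this way satisfies
$$|\Theta|+\sigma|\nabla\Theta|\leq C\sigma^{M-1/2}.$$
As $\Theta$ is harmonic for $r<\frac12\lambda\sigma$, we also have $|\partial_r\Theta|\leq Cr\sigma^{M-5/2}$.

Put $\xi=(\ell^{-2}\Theta,0)$ and $\psi_2=\Pi\xi$. Then $\|\psi_2\|_1\leq C$, because $\ell\leq C\sigma$. Write $E:=\sigma^{M-1/2}\eps\ell^{-5}$. From $\Delta=\Delta'+4r^{-1}\partial_r$, \eqref{slow} and \eqref{laplell} we get
$$-\Delta(\ell^{-2}\Theta)=r^2\ell^{-2}F'+6\ell^{-4}\Theta-4\theta^2\eps^2\ell^{-4}r^{-1}\partial_r\Theta+O(E).$$
With Lemma \ref{l:app}(2) this gives $-\Delta\xi-V\xi=(F',0)+O(E)$. Next,
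$$\mathcal D\psi_2=\Pi(-\Delta\xi-V\xi)+2\nabla\langle\xi,u_1\rangle\cdot\nabla u_1+\langle\xi,u_1\rangle\,\tau .$$
Since $\langle\xi,u_1\rangle=\ell^{-2}\langle\Theta,\varphi_1\rangle$, the last two terms are $O(E)$ by Lemma \ref{l:app}(1). Moreover $\Pi(F',0)=F_2+O(|\varphi_1||F_2|)$, because $F_2$ is equivariant and orthogonal to $u_1$. Thus
$$\mathcal D(\vartheta\psi_1+\psi_2)=F+O(E),\qquad \ell^2E/\bb\leq C(\eps/\sigma)^{1/2}=o(1).\qedhere$$
\end{proof}

\section{Quadratic estimates and the Newton iteration}\label{s:newton}

\begin{theorem}\label{t:exist}
For $R$ small there is a smooth equivariant harmonic map $u_0$ on $0<\sigma<R$ with
$$|u_0-u_1|+\ell|\nabla(u_0-u_1)|\leq C\bb,\qquad|\nabla u_0|^2\leq6.2\,\ell^{-2}.$$
\end{theorem}

\begin{proof}
Let $v=u_1+\psi$ with $\psi\perp u_1$, and put $Y=\Delta v-2\nabla\log|v|\cdot\nabla v$. The map $v/|v|$ is harmonic exactly when $Y$ is parallel to $v$, that is, when $\Pi Y=\langle Y,u_1\rangle\psi$. This equation reads
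$$\mathcal D\psi=\tau+\mathcal C(\psi),\qquad \mathcal C(\psi):=-2\Pi(\nabla\log|v|\cdot\nabla v)-\big(\langle Y,u_1\rangle+V\big)\psi .$$
By \eqref{normal} and $|v|^2=1+|\psi|^2$, the term $\mathcal C(\psi)$ depends only on $\psi$ and $\nabla\psi$, and it is at least quadratic in them. Lemma \ref{l:app}(1) and \eqref{small} give, for $\|\psi\|_1,\|\psi'\|_1\leq1$,
$$\|\mathcal C(\psi)-\mathcal C(\psi')\|_0\leq C\sup\bb\;\|\psi-\psi'\|_1\leq CR\,\|\psi-\psi'\|_1 .$$
Hence $\psi\mapsto\mathcal G(\tau+\mathcal C(\psi))$ is a contraction of the unit ball for small $R$. Its fixed point is smooth for $\sigma>0$ by elliptic regularity. We take $u_0=v/|v|$. The bound on $|\nabla u_0|^2$ follows from Lemma \ref{l:app}(2) and \eqref{small}.
\end{proof}

\section{Perturbation of a linear space of singularities}\label{s:bar}

In Sections \ref{s:bar}--\ref{s:metric} we take $a=1$, $k=0$, $P_0=1$ and $q=1$, and we write $t$ for $y$. Then $m=60$, $M=80$ and
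$$\Psi=\frac{\operatorname{Im}(t+ir)^{61}}{61\,r}.$$
Fix a small $R$ and write $u_0=(\varphi_0,\rho_0\omega)$.

\begin{lemma}\label{l:base}
We have $u_0=(\cos h_0,\sin h_0\;\omega)$ with $0\leq h_0<\pi$, and:
\begin{enumerate}
\item $\sin h_0\geq cr/\ell$ and $h_0\leq Cr/\ell$;
\item $r^2|\frac\pi2-h_0|\leq C\sigma^{60}$ and $|r^2(\frac\pi2-h_0)-\Psi|\leq C(\sigma^{90}r^{-1}+\sigma^{65})$;
\item $(h_0-\frac\pi2)_+\leq Cr^2$;
\item $|\varphi_0|+r|\nabla\varphi_0|\geq c\sigma^{58}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\rho_1$ is comparable to $r/\ell$, and Theorem \ref{t:exist} gives $|\rho_0-\rho_1|\leq C\bb r/\ell$. On a fixed thin cone $r\leq\lambda'\sigma$ we have $\Psi\geq c\sigma^{60}$. There $\varphi_1\geq c\sigma^{60}\ell^{-2}$ and $\bb\leq C\sigma^{65}\ell^{-2}$, so $\varphi_0\geq c\sigma^{60}\ell^{-2}$. This proves (1), and also (3) and (4) on the cone.

For $r\leq\sigma^{30}$, statement (2) is trivial. For $r\geq\sigma^{30}$ it follows from Lemma \ref{l:app}(4), the bound $r^2\bb\leq\sigma^{65}$ and $|\arcsin\varphi_0-\varphi_0|\leq C|\varphi_0|^3$. Off the cone, (2) implies (3).

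Finally, off the cone $\varphi_0-r^{-2}\Psi$ and $\sigma\nabla(\varphi_0-r^{-2}\Psi)$ are $O(\sigma^{59})$. The function $r^{-2}\Psi$ is homogeneous of degree $58$ and has only simple zeros. This gives (4).
\end{proof}

Now add variables $z\in\R^{n-8}$. We keep the notation $\sigma=(r^2+t^2)^{1/2}$ and regard $u_0$ as independent of $z$. It is singular exactly on $\{\sigma=0\}$.

Let $K\subset\R^{n-8}$ be closed, with nonempty complement. Choose a regularized distance \cite[Ch.~VI]{St}: a smooth function $d\leq1$ on $\R^{n-8}\setminus K$, comparable to $\min\{1,\operatorname{dist}(\cdot,K)\}$, with $|\nabla^jd|\leq C_jd^{1-j}$. For small $\delta>0$ put
$$\varrho:=\delta^2d^2,\qquad\chi:=\exp(-\varrho^{-1/2}),\qquad p:=\sigma^{60}+\chi,\qquad\mathcal N:=\{z\notin K,\ \sigma<\varrho(z)\}.$$
From here on, constants do not depend on $\delta$. For $j=1,2$ we have
\begin{equation}\label{chi}
|\nabla^j\chi|\leq C(\delta/\varrho)^j\chi,\qquad|\nabla^j\varrho|\leq C(\delta/\varrho)^j\varrho .
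\end{equation}
With a constant $A\geq 1$, define
\begin{align*}
W_+&:=\chi\,\big(1+\delta(1-\sigma^2/\varrho^2)\big),\\
W_-&:=\chi\,\big(1-\delta(1-\sigma^2/\varrho^2)-A(\sigma^{15}+\chi^{1/4})r^{-1/2}\big).
\end{align*}

\begin{lemma}\label{l:bar}
For $A$ large and then $\delta$ small, \eqref{scalar} has an invariant solution $h=h_0-w\in W^{1,2}_{loc}(\mathcal N)$ with
$$\max\{r^{-2}W_-,0\}\leq w\leq\min\{r^{-2}W_+,h_0\}.$$
\end{lemma}

\begin{proof}
The equation for $w$ is
\begin{equation}\label{weq}
-\Delta w=3r^{-2}\big(\sin2(h_0-w)-\sin2h_0\big)=r^{-2}(6-12\cos^2\bar h)\,w,
\end{equation}
where $\bar h$ lies between $h_0-w$ and $h_0$. Both $0$ and $h_0$ are solutions.

By \eqref{chi}, $\Delta'W_+\leq\chi\varrho^{-2}(-8\delta+C\delta^2)\leq0$. So $r^{-2}W_+$ is a supersolution, by \eqref{conj}.

For $W_-$, note that $\Delta'r^{-1/2}=-\frac14r^{-5/2}$ and
$$\Delta'(\sigma^{15}r^{-1/2})=-\tfrac14\sigma^{15}r^{-5/2}+O(\sigma^{13}r^{-1/2})\leq-\tfrac9{40}\sigma^{15}r^{-5/2}+C .$$
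Using \eqref{chi} and $r\leq\varrho$, we obtain for small $\delta$
$$\Delta'W_-\geq\chi\Big(\delta\varrho^{-2}-CA+\tfrac A5(\sigma^{15}+\chi^{1/4})r^{-5/2}\Big)\geq\tfrac A5\,\chi\,p^{1/4}r^{-5/2}.$$

Where $W_->0$ we have $r^2\geq A^4p$. There Lemma \ref{l:base}(2) gives $r^{-2}W_-\leq h_0$ for large $A$. For $w=r^{-2}W_-$ it also gives $\cos^2\bar h\leq Cp^2r^{-4}$, with $C$ independent of $A$. Hence
$$12r^{-2}W_-\cos^2\bar h\leq C\chi p^2r^{-6}\leq C\chi p^{1/4}r^{-5/2}\leq\Delta'W_-$$
for large $A$. By \eqref{conj}, $\max\{r^{-2}W_-,0\}$ is a subsolution.

We solve the Dirichlet problem on an exhaustion of $\mathcal N$ by bounded invariant open sets, with the subsolution as boundary value. By Lemma \ref{l:comp} the solutions lie between the two barriers. They are uniformly bounded, hence locally bounded in $W^{1,2}$, and a subsequence converges to a solution.
\end{proof}

\section{A priori estimates}\label{s:apriori}

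The map $u^\sharp:=(\cos h,\sin h\;\omega)$ lies in $W^{1,2}_{loc}(\mathcal N)$. It is smooth and harmonic off the axis, hence weakly harmonic.

\begin{theorem}\label{t:smooth}
For $\delta$ small, $u^\sharp$ is smooth at every point of $\mathcal N$ with $\sigma\leq\varrho/2$, and it satisfies $r^2|\nabla u^\sharp|^2\leq6.2$ there.
\end{theorem}

\begin{proof}
Otherwise there are $\delta_i\to0$ and points $(x_i,t_i,z_i)$ at which the assertion fails. Let $r_i$ and $p_i$ be the values of $r$ and $p$ at these points. After passing to a subsequence, we are in one of two cases.

\smallskip
\noindent{\bf Case 1: $r_i^2/p_i\to\infty$.} On the ball of radius $r_i/4$ about the point, Lemmas \ref{l:base}(2) and \ref{l:bar} give $|\frac\pi2-h|\leq Cp_i/r_i^2\to0$. The interior gradient estimate for \eqref{scalar} gives $r_i|\nabla h|\to0$ at the centre. Since $r^2|\nabla u^\sharp|^2=r^2|\nabla h|^2+6\sin^2h$, this is a contradiction.

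\smallskip
\noindent{\bf Case 2: $r_i^2\leq Cp_i$.} Put $e_i^2:=t_i^{60}+\chi(z_i)$. Then $e_i\to0$ and $p_i\leq C(e_i^2+p_i^{30})$, so $r_i\leq Ce_i$. We compare $h$ with the fibre solution $H_i:=H(r/e_i)$.

Let $B_i$ be the ball of radius $e_i^{1/2}$ about $(0,t_i,z_i)$ in $\R^3\times\R\times\R^{n-8}$. Its radius is $o(\varrho(z_i))$ and $o(e_i^{1/30})$. Hence on $B_i$
$$\sigma^{60}\leq Ce_i^2,\qquad\Psi=t_i^{60}+o(e_i^2),\qquad\chi=\chi(z_i)(1+o(1)).$$
On the part of $B_i$ where $r\geq e_i^{3/4}$, Lemmas \ref{l:base}(2) and \ref{l:bar} now give
$$r^2(\tfrac\pi2-h)=r^2(\tfrac\pi2-h_0)+r^2w=e_i^2(1+o(1)).$$
The same holds with $H_i$ in place of $h$. On all of $B_i$ both expressions are $O(e_i^2)$. So the mean of $e_i^{-2}r^2|h-H_i|$ over $B_i$ tends to zero. This function is subharmonic by Lemma \ref{l:comp}, so it tends to zero uniformly on the ball of half the radius.

Rescale $\R^n$ by $e_i^{-1}$ about $(0,t_i,z_i)$. We have shown that $h\to H(r)$ uniformly on compact sets disjoint from the axis.

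Before rescaling, $0\leq h\leq h_0$ and Lemma \ref{l:base}(3) give
$$\Delta h\geq-6r^{-2}(h_0-\tfrac\pi2)_+\geq-C$$
weakly, also across the axis. After rescaling, $\Delta h\geq-Ce_i^2$. The mean value inequality then gives $h\leq C\eta+o(1)$ on compact subsets of $\{r\leq\eta\}$, for every $\eta>0$.

Thus the rescaled maps $u^\sharp$ converge to $\mathcal U(\cdot\,;1,1)$ uniformly on all compact sets. By (R) they are smooth there for large $i$ and converge in $C^1$. The rescaled points stay bounded, and $s^2V_*\leq6$. This is again a contradiction.
\end{proof}

\section{Correction of the metric}\label{s:metric}

Let $\zeta$ be a smooth function of $\sigma/\varrho$, with values in $[0,1]$, that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac13,\infty)$. Put
$$h_*:=h_0-\zeta w,\qquad u_*=(\varphi_*,\rho_*\omega):=(\cos h_*,\sin h_*\;\omega)$$
on $\mathcal N$, and $u_*:=u_0$ elsewhere. This map is harmonic off the axis, except in the shell $\frac14\leq\sigma/\varrho\leq\frac13$.

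We estimate it on $\mathcal S:=\{\frac1{10}\leq\sigma/\varrho\leq\frac12\}$. A smooth function on $\mathcal S$ is \emph{negligible} if each of its derivatives, including the function itself, is $O(\varrho^j)$ for every $j$. It is \emph{moderate} if each derivative is bounded by some power of $\varrho^{-1}$. The constants must be independent of $\delta$.

By Taylor's formula in $x$, both classes are preserved when a smooth equivariant field $f\omega$ is replaced by $f/r$. They are also preserved when an invariant function vanishing on the axis is divided by $r^2$.

\begin{lemma}\label{l:neg}
On $\mathcal S$, the functions $w/r$ and $u_*-u_0$ are negligible. The maps $u_0$ and $u_*$ and the function $r/\sin h_*$ are moderate.
\end{lemma}

\begin{proof}
In \eqref{weq} we have $6-12\cos^2\bar h\leq6\sin^2\bar h\leq6h_0^2$. Lemma \ref{l:base}(1) therefore gives $-\Delta w\leq C\ell^{-2}w$. We apply the local maximum estimate on balls of radius $c\ell$ and use $w\leq2\chi r^{-2}$. This yields
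$$|u^\sharp-u_0|\leq w\leq C\chi\ell^{-2}.$$
On $\mathcal S$ we have $\ell\geq c\varrho^{31}$ by \eqref{epsbound}, so the right side is $O(\varrho^j)$ for every $j$.

Since $|\nabla u_0|\leq C/\ell$, both maps have small oscillation on balls of radius $c\ell$. By (R) they are moderate, and by interpolation $u^\sharp-u_0$ is negligible. The identity
$$\frac{\sin w}r=\frac{\sin h_0}r\cos h-\cos h_0\,\frac{\sin h}r$$
shows that $w/r$ is negligible. The remaining assertions follow from the addition formulas for $h_0-\zeta w$ and Lemma \ref{l:base}(1).
\end{proof}

\begin{theorem}\label{t:metric}
For $\delta$ small there is a smooth metric $g$ on $\{\sigma<R\}$ for which $u_*$ is harmonic off the axis. Its difference from the Euclidean metric has $C^j$-norm $O(\delta^2)$ for every $j$.
\end{theorem}

\begin{proof}
Let $e:=\Delta h_*-3r^{-2}\sin2h_*$. The Euclidean tension of $u_*$ is $e\,(-\sin h_*,\cos h_*\;\omega)$. By Lemma \ref{l:neg} it is negligible, and so is $e_1:=e/\sin h_*$. Both are supported in the shell.

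For invariant functions $\mu$ and $f$, consider the metric
$$g=\big(e^{\mu}(1+f)^3\big)^{2/(n-2)}\big(dr^2+dt^2+|dz|^2+(1+f)^{-1}r^2g_{S^6}\big),$$
where $e^\mu$ denotes the exponential. It is smooth if $\mu$ and $f/r^2$ are smooth and small. The $g$-energy of an equivariant map is
$$\int\big(|\nabla h|^2+6(1+f)r^{-2}\sin^2h\big)\exp\mu$$
with respect to Euclidean measure. So $u_*$ is $g$-harmonic off the axis exactly when
\begin{equation}\label{corr}
e_1\sin h_*+\nabla\mu\cdot\nabla h_*=6fr^{-2}\sin h_*\cos h_* .
\end{equation}

Let $D:=r^2|\nabla h_*|^2+\cos^2h_*$. It is moderate, since $|\nabla h_*|^2=|\nabla\varphi_*|^2/\sin^2h_*$. By Lemmas \ref{l:base}(4) and \ref{l:neg}, $D\geq c\varrho^{116}$, so $1/D$ is moderate too. Define
$$S:=\frac{r^2e_1}D,\qquad\mu:=S\cos h_*,\qquad f:=\frac{r^2}6\Big(\frac{e_1\cos h_*}D-\frac{\nabla S\cdot\nabla\varphi_*}{\sin^2h_*}\Big).$$
Then
$$\nabla\mu\cdot\nabla h_*=\cos h_*\,\nabla S\cdot\nabla h_*-S\sin h_*\,|\nabla h_*|^2,\qquad e_1-S|\nabla h_*|^2=\frac{e_1\cos^2h_*}D .$$
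Together with $\nabla\varphi_*=-\sin h_*\nabla h_*$, these identities give \eqref{corr}.

The invariant function $\nabla S\cdot\nabla\varphi_*$ vanishes on the axis. Hence $\mu$ and $f/r^2$ are smooth and negligible, and they are supported in the shell. Since $\varrho\to0$ as $z\to K$, their extensions by zero are smooth. Since $\varrho\leq\delta^2$, their $C^j$-norms are $O(\delta^2)$.
\end{proof}

\section{Proofs of the main theorems}\label{s:main}

\begin{proof}[Proof of Theorem \ref{thm:point}]
Let $u_0$ be the map of Theorem \ref{t:exist}. It is smooth for $0<\sigma<R$, and it is minimizing by Lemma \ref{l:min}.

By Lemma \ref{l:app}, Theorem \ref{t:exist} and \eqref{small}, the maps $u_0(\lambda\,\cdot)$ converge to $(0,\omega)$ as $\lambda\to0$, locally uniformly off the axis. By (R) the convergence there is smooth. The bound $|\nabla u_0|^2\leq6.2\,r^{-2}$ then gives convergence in $W^{1,2}_{loc}$. This proves (2). The tangent map is not constant, so (1) follows.

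On a small sphere, $u_0$ is uniformly close to $u_1$. The map $u_1$ is the normalization of $(b\Psi,x)$ for a positive function $b$. We deform $b$ to $1$, then $\Psi(r,y)$ to $P(y)$ through $\Psi(\lambda r,y)$, and then $P$ to $P_0$. No zero appears, because $P(y)\neq0$ where $x=0$. The normalization of $(P_0(y),x)$ is the sevenfold suspension, so (3) holds. A dilation carries the ball of radius $R$ to the unit ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:set}]
If $K=\R^{n-8}$, take $u_0$. Otherwise take $u_*$ and the metric of Theorem \ref{t:metric}. By Theorems \ref{t:exist} and \ref{t:smooth}, $u_*$ is smooth outside $\{\sigma=0\}\times K$. For $z\in K$, its restriction to the slice through $z$ is $u_0$, which has no limit at $\sigma=0$. Hence $\sing u_*=\{\sigma=0\}\times K$.

Theorems \ref{t:exist} and \ref{t:smooth} and Lemma \ref{l:neg} give $|\nabla u_*|^2\leq6.24\,r^{-2}$ for small $\delta$. By Lemma \ref{l:min}, $u_*$ is minimizing for $g$. To obtain the domain $B^8\times\R^{n-8}$, apply this to the set $RK$ and dilate by $R^{-1}$.
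\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $a=k+1=n-7$ and write $y=(y_1,y')\in\mathbb C\times\R^{a-2}$. The maps $(y_1^j,y')$ and $(\bar y_1^{\,j},y')$ with $j\geq1$, together with a nonzero constant map, have all possible local degrees. For stable classes, combine Theorem \ref{thm:point} with Lemma \ref{l:germ}.
\end{proof}

\appendix
\section{Polynomial germs}

\begin{lemma}\label{l:germ}
Every element of the stable homotopy groups of spheres is the class of $P_0/|P_0|$ on small spheres, for some polynomial map $P_0$ with no zero in a punctured neighbourhood of the origin.
\end{lemma}

\begin{proof}
Represent the class by a nonempty closed framed manifold $Z$. By the Nash--Tognoli theorem \cite[Ch.~14]{BCR}, we may take $Z$ to be a nonsingular real algebraic subset of $\R^b$, with $b$ large. Let $k$ be its codimension.

Let $p_1,\dots,p_N$ generate the ideal of $Z$. Their differentials span the conormal bundle. Write the framing as a combination of them with continuous coefficients, and approximate the coefficients by polynomials. This gives a polynomial map $G:\R^b\to\R^k$ that vanishes on $Z$ and whose differential induces the framing, up to homotopy. Near $Z$ it has no other zeros.

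Put $Q=\sum p_i^2$. By the {\L}ojasiewicz inequality at infinity, $Q(v)\geq c|v|^{-L}$ for large $|v|$ and some $L\geq1$. Choose integers $d\geq\max\{\deg G,\deg Q\}$ and $j\geq d+L$. On $\R^b\times\R$ define the polynomial map
$$P_0(y',t):=\big(t^dG(y'/t),\ t^{2j+1}-t^{2d}Q(y'/t)-|y'|^{2j+2}\big).$$

Suppose the last component is nonnegative at a small point $(y',t)\neq0$. Then $t>0$, and $v=y'/t$ satisfies $|v|^{2j+2}\leq1/t$ and $Q(v)\leq t^{2L+1}$. These inequalities force $v$ to be bounded, and then close to $Z$. If the first component also vanishes, then $v\in Z$ and the last component is positive.

So $P_0$ has no zero in a punctured neighbourhood of the origin. On a small sphere, the preimage of $(0,1)$ under $P_0/|P_0|$ is a transversally cut out copy of $Z$ with the given framing. By the Pontryagin--Thom construction the class is the given one, possibly after a reflection.
\end{proof}

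\begin{thebibliography}{99}

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, Berlin, 1998.

\bibitem{BCL} H. Brezis, J.-M. Coron and E. H. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. \textbf{107} (1986), 649--705.

\bibitem{CHS} L. Caffarelli, R. Hardt and L. Simon, \emph{Minimal surfaces with isolated singularities}, Manuscripta Math. \textbf{48} (1984), 1--18.

\bibitem{DS} S. Dostoglou and D. A. Salamon, \emph{Self-dual instantons and holomorphic curves}, Ann. of Math. (2) \textbf{139} (1994), 581--640.

\bibitem{GH} M. Giaquinta and S. Hildebrandt, \emph{A priori estimates for harmonic mappings}, J. Reine Angew. Math. \textbf{336} (1982), 124--164.

\bibitem{H} R. Hardt, \emph{Singularities of harmonic maps}, Bull. Amer. Math. Soc. \textbf{34} (1997), 15--34.

\bibitem{HL} R. Hardt and F.-H. Lin, \emph{The singular set of an energy minimizing map from $B^4$ to $S^2$}, Manuscripta Math. \textbf{69} (1990), 275--289.

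\bibitem{HKW} S. Hildebrandt, H. Kaul and K.-O. Widman, \emph{An existence theorem for harmonic mappings of Riemannian manifolds}, Acta Math. \textbf{138} (1977), 1--16.

\bibitem{JK} W. J\"ager and H. Kaul, \emph{Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems}, J. Reine Angew. Math. \textbf{343} (1983), 146--161.

\bibitem{J} R. Janner, \emph{Heat flow on the moduli space of flat connections and Yang-Mills theory}, arXiv preprint (2010).

\bibitem{Li} X. Li, \emph{Optimal regularity of stable harmonic maps to spheres}, arXiv:2608.20272.

\bibitem{Liu} Z. Liu, \emph{On a conjecture of Almgren: area-minimizing submanifolds with fractal singular sets}, arXiv preprint (2021).

\bibitem{NV} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. (2) \textbf{185} (2017), 131--227.

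\bibitem{R} T. Rivi\`ere, \emph{Everywhere discontinuous harmonic maps into spheres}, Acta Math. \textbf{175} (1995), 197--226.

\bibitem{SU} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. \textbf{17} (1982), 307--335.

\bibitem{S83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. (2) \textbf{118} (1983), 525--571.

\bibitem{S95} L. Simon, \emph{Rectifiability of the singular set of energy minimizing maps}, Calc. Var. Partial Differential Equations \textbf{3} (1995), 1--65.

\bibitem{S23} L. Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. (2) \textbf{197} (2023), 1205--1234.

\bibitem{St} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

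\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, arXiv preprint (2021).

\end{thebibliography}

\end{document}
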